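\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\step}[1]{\medskip\emph{#1}\quad}

\begin{document}

\title{\textbf{\Large Recovering scenery entropy over a loosely Bernoulli base}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
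A walk driven by a cocycle and moving through a stationary scenery defines a skew product. If the walk is recurrent, the scenery contributes nothing to the entropy of this system. Austin showed that the scenery entropy is nevertheless monotone under factor maps, for H\"older cocycles over Gibbs measures whose local times obey an invariance principle.

We prove this over every Bernoulli, or even loosely Bernoulli, base. The cocycle is merely measurable, and needs only a logarithmic moment and order-of-magnitude bounds on its returns and its range. No mixing rate, continuity or limit theorem is used. When the base has finite positive entropy, the scenery entropy is invariant even under Kakutani equivalence. Counterexamples show that the hypotheses on the base, the returns and the range are all needed. In particular, Donsker's invariance principle over a Bernoulli base is not enough.
\end{abstract}

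\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Historical overview}

Let $\bY=(Y,\nu,S)$ be an invertible probability-preserving (`p.-p.') system, let $\s:Y\to\R^d$ be measurable, and let $\bX=(X,\mu,T)$ be an ergodic p.-p.\ action of $\R^d$. The \textbf{generalized random walk in random scenery} $\bY\ltimes_\s\bX$ is the transformation
\[(y,x)\mapsto(Sy,T^{\s(y)}x)\qquad\text{of }(Y\times X,\nu\otimes\mu).\]
The ergodic sums $\s_t=\sum_{a=0}^{t-1}\s\circ S^a$ are the positions of the walker, and $x$ is the scenery. Fibre actions are ergodic throughout the paper. They may also be actions of $\Z^d$ when $\s$ takes values in $\Z^d$.

Kalikow~\cite{Kal82} proved that simple random walk in an i.i.d.\ scenery is not loosely Bernoulli. His argument was extended to asymptotically Brownian cocycles by Rudolph~\cite{Rud88}, to other lattice walks by den Hollander and Steif~\cite{dHS97}, and to actions of higher rank in~\cite{DDKN22}.

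Distinguishing these systems from one another is harder, since for a recurrent walk they all have entropy $\h(\bY)$. The scenery entropy $\h(\bX)$ was recovered from non-invertible versions of them in~\cite{HHR00,Bal03}, and from the extension over the given base in~\cite{Aar12,DK17}. Arbitrary factor maps between the invertible systems were treated by Austin.

\medskip
\noindent\textbf{Theorem (\cite{Aus14})}\quad\emph{Let $\bY$ be a mixing subshift of finite type with the Gibbs measure of a H\"older potential. Let $\s:Y\to\R$ be a H\"older non-coboundary of mean zero, whose paths and local times converge jointly to those of Brownian motion. If $\bY\ltimes_\s\bX_2$ is a factor of $\bY\ltimes_\s\bX_1$, then $\h(\bX_1)\geq\h(\bX_2)$.}
\medskip

Invariance principles for local times were proved for Markov chains in~\cite{BK14}. Bromberg~\cite{Bro14,Bro15} extended them to aperiodic observables with quasi-compact transfer operators, and noted the application to this theorem.

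Austin's proof also depends on the fast mixing of the base and the H\"older continuity of the cocycle. At the end of~\cite[Section 7]{Aus14} he asks whether his upper bound survives when the base is only known to be Bernoulli. Carrasco-Vargas~\cite[Question 1.1]{CV25} asks whether $\h(\bX)$ is an isomorphism invariant over a general base, and in~\cite{CV26} settles the case of a particular step function over a rotation. This paper gives a general answer over all loosely Bernoulli bases, under assumptions that involve only the law of the walk.

\subsection{Statement of the main results}

Two ergodic systems are \textbf{Kakutani equivalent} if they have isomorphic induced systems. A system is \textbf{loosely Bernoulli} if it is Kakutani equivalent to an irrational rotation or to a Bernoulli shift, possibly of infinite entropy~\cite{ORW82}.

We say that $\bZ_2$ is a \textbf{factor of $\bZ_1$ at speed $\lambda$} if there are positive-measure sets $A_i\subseteq Z_i$ such that the system induced on $A_2$ is a factor of the one induced on $A_1$, and $\lambda$ is the measure of $A_2$ divided by that of $A_1$. Here the $\bZ_i$ must be ergodic unless $A_i=Z_i$. Ordinary factor maps have speed $1$.

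Write $|\cdot|$ for the maximum norm and $[a;b)$ for an interval of integers. We measure the returns and the \textbf{essential range} of the walk by
\[G_n:=\sum_{t\in[0;n)}\nu\{|\s_t|\leq1\},\qquad
V_n(\eps,L):=\min_{\substack{A\subseteq[0;n)\\ |A|\geq(1-\eps)n}}\vol\Big(\bigcup_{t\in A}\big(\s_t+[-L,L]^d\big)\Big).\]
The second is a random variable on $(Y,\nu)$.

\begin{dfn}
The cocycle $\s$ is \textbf{regular} if there are $\gamma>0$, $p>1/\gamma$ and a non-decreasing sequence with $n^\gamma\lesssim a_n=o(n)$ such that:
\begin{itemize}
\item[(R1)] $(\log^+|\s|)^p$ is integrable;
\item[(R2)] $G_n=O(n/a_n)$;
\item[(R3)] for every $\eps>0$ there is an $M$ such that $\limsup_n\nu\{V_n(\eps,L)>Ma_n\}<\eps$ for all $L$.
\end{itemize}
\end{dfn}

\noindent\textbf{Theorem A}\quad\emph{Let $\bY$ be loosely Bernoulli and let $\s:Y\to\R^d$ be regular. If $\bY\ltimes_\s\bX_2$ is a factor of $\bY\ltimes_\s\bX_1$, or more generally a factor at speed $1$, then $\h(\bX_1)\geq\h(\bX_2)$. If $0<\h(\bY)<\infty$ and the two skew products are Kakutani equivalent, then $\h(\bX_1)=\h(\bX_2)$.}
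\medskip

Condition (R3) holds whenever $\s_n/a_n^{1/d}$ is tight (Lemma~\ref{lem:range}). So an integrable real cocycle is regular as soon as
\begin{equation}\label{eq:simple}
\s_n/n^\gamma\ \text{is tight and}\quad\nu\{|\s_n|\leq1\}=O(n^{-\gamma}),\qquad\text{for some }\gamma\in(0,1).
\end{equation}
In particular, Theorem A applies to any centred observable of a Bernoulli system that satisfies a non-degenerate Berry--Esseen estimate. This includes all of Austin's pairs, with no assumption on local times. It also applies to random walks with centred stable steps of index in $(1,2]$, and to fractional Gaussian noise of any Hurst exponent.

For Gibbs measures we can compare different bases and include planar walks. A \textbf{Gibbs pair} consists of a base as in Austin's theorem and a mean-zero H\"older function $\s:Y\to\R^d$, $d\in\{1,2\}$, such that $\Sigma:=\lim_n\frac1n\mathrm{Cov}(\s_n)$ is non-singular.

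\medskip
\noindent\textbf{Theorem B}\quad\emph{The cocycle of a Gibbs pair is regular. Let $\bZ_1,\bZ_2$ be skew products over Gibbs pairs of the same dimension $d$. If $\bZ_2$ is a factor of $\bZ_1$ at speed $\lambda$, then
\[\sqrt{\det\Sigma_2}\;\h(\bX_2)\leq\lambda^{d/2}\sqrt{\det\Sigma_1}\;\h(\bX_1).\]
Among ergodic skew products over Gibbs pairs with $0<\h(\bX)<\infty$, both $d$ and $\sqrt{\det\Sigma}\;\h(\bX)/\h(\bY)^{d/2}$ are Kakutani invariants.}
\medskip

For example, let $A$ be a hyperbolic automorphism of $\mathbb T^2$ and $(g^t)$ the geodesic flow of a closed hyperbolic surface. The maps $(x,q)\mapsto(Ax,g^{r\sin2\pi x_1}q)$ are real-analytic, volume-preserving K-automorphisms~\cite{Kat80,Rud88}. Coding $A$ by a Markov partition gives the following.

\medskip
\noindent\textbf{Corollary C}\quad\emph{For distinct $r>0$ these maps are not Kakutani equivalent.}
\medskip

Austin deduced their non-isomorphism from his local-time hypothesis. Uncountably many Kakutani classes of $C^\infty$ K-automorphisms also result from the quite different constructions of Gerber and Kunde~\cite{GK23}.

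Some hypotheses are necessary in Theorem A. Section~\ref{sec:counter} shows that it fails over a K-automorphism even for simple random walk, and that it fails without (R3). It also fails for an integrable cocycle over a Bernoulli shift that satisfies Donsker's invariance principle.

\subsection{An inequality between ranges}

These results all follow from one inequality, which involves no normalizing sequence. Call $\s$ \textbf{recurrent} if the expected number of unit lattice cubes that it visits before time $n$ is $o(n)$. Call it \textbf{spreading}, with exponents $\gamma>0$ and $p>1/\gamma$, if it is recurrent, satisfies (R1), and has $G_n=O(n^{1-\gamma})$.

\medskip
\noindent\textbf{Theorem D}\quad\emph{For $i=1,2$ let $\bZ_i=\bY_i\ltimes_{\s^{(i)}}\bX_i$, where $\s^{(i)}$ takes values in $\R^{d_i}$. Suppose that $\bY_1$ is loosely Bernoulli, that $\s^{(2)}$ is spreading with exponents $\gamma$ and $p$, and that $(\log^+|\s^{(1)}|)^p$ is integrable. Suppose also that $\bZ_2$ is a factor of $\bZ_1$ at speed $\lambda$.}

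\emph{Fix real numbers $h_1>\h(\bX_1)$, $0<h_2<\h(\bX_2)$, $0<\eps<\eps'<1$ and $\delta,L_0>0$. Then there is an $L'$ such that, for all sufficiently large $n$ and all $v>0$,
\[\nu_2\big\{h_2V^{(2)}_n(\eps',L_0)>v\big\}\leq\nu_1\big\{h_1V^{(1)}_{\lfloor\lambda n\rfloor}(\eps,L')>v\big\}+\delta.\]}

Nothing is assumed about $\bY_2$, so Kalikow's theorem also extends.

\medskip
\noindent\textbf{Corollary E}\quad\emph{If $\bY$ is any p.-p.\ system, $\s$ is spreading and $\h(\bX)>0$, then $\bY\ltimes_\s\bX$ is not loosely Bernoulli.}
\medskip

The proof plays two facts against each other. First, an $n$-step name in the base of $\bZ_1$ shares very little information with the scenery of $\bZ_2$. This is because successive base names are nearly independent, while successive views of the scenery have a small entropy rate. Second, most of the scenery of $\bZ_2$ visited in these $n$ steps can be decoded from that base name, the visited scenery of $\bZ_1$, and a short message. So the scenery of $\bZ_1$ must supply the information.

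The message lists the positions of the two walkers on sparse, Cantor-like sets of times. These sets originate in Kalikow's argument and were made explicit by Austin, who also stressed the role of mutual information. The new point is to read the scenery from the base name only on those sets. We then never have to reconstruct a whole trajectory of the cocycle, which is where regularity and mixing were needed.

\subsection{Outline of the remaining sections}

Section~\ref{sec:prelim} collects elementary facts, and Section~\ref{sec:common} places the two systems on one probability space. Section~\ref{sec:cantor} constructs the Cantor sets, and Section~\ref{sec:info} proves the information bound. These are combined in Section~\ref{sec:main} to prove Theorem D, from which Section~\ref{sec:conseq} deduces the other results. Sections~\ref{sec:counter} and~\ref{sec:further} contain counterexamples and questions.

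\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and ranges}

An \textbf{$L$-cube} is a set $Lz+[0,L)^d$ with $z\in\Z^d$. Integer and fractional parts are taken coordinatewise. For a finite partition $\cP$ and a set $\Gamma$, the name $\cP^\Gamma(x)$ lists the cells $\cP(T^zx)$ for the lattice points $z\in\Gamma$. The entropy of an $\R^d$-action is that of its $\Z^d$-subaction. We use the $L^1$ Shannon--McMillan theorem for ergodic $\Z^d$-actions~\cite{OW87}.

\begin{lem}\label{lem:range}
\emph{(a)} For $\eps<1$ and $c>0$ one has $\nu\{V_n(\eps,1)<cn/G_n\}\leq2c/(1-\eps)^2$.

\emph{(b)} A regular cocycle is spreading.

\emph{(c)} If $a_n\uparrow\infty$ and $\s_n/a_n^{1/d}$ is tight, then \emph{(R3)} holds.
\end{lem}

\begin{proof}
(a) Let $\Pi$ count the pairs $(t,t')\in[0;n)^2$ for which $\s_t$ and $\s_{t'}$ lie in the same $1$-cube. By stationarity, $\E\Pi\leq2nG_n$. By Cauchy--Schwarz, any $(1-\eps)n$ times occupy at least $(1-\eps)^2n^2/\Pi$ such cubes. Now apply Markov's inequality.

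(b) At most $V_n(\eps,1)+\eps n$ unit cubes are visited, so (R3) gives recurrence. The bound on $G_n$ follows from (R2).

(c) Choose $M$ with $\nu\{|\s_t|>Ma_t^{1/d}\}<\eps^2/2$ for all $t\geq1$. By Markov's inequality, $V_n(\eps,L)\leq(2Ma_n^{1/d}+2L)^d$ with probability at least $1-\eps/2$.
\end{proof}

\subsection{The lattice extension}\label{subs:lattice}

Given $\bY\ltimes_\s\bX$, adjoin an independent uniform variable $\theta\in[0,1)^d$ which moves by $\theta\mapsto\{\theta+\s(y)\}$. Put
\[s_t:=\lfloor\theta+\s_t\rfloor,\qquad\xi:=T^{-\theta}x.\]
Then $(s_t)$ is a $\Z^d$-valued cocycle over the extended system. The point $\xi$ has law $\mu$, is independent of $(y,\theta)$, and is moved to $T^{s_t}\xi$ after $t$ steps. If $\s$ is recurrent, then
\begin{equation}\label{eq:rec}
\E\,\#\{s_t:t\in[0;n)\}=o(n).
\end{equation}
In that case the fibre $\xi$ contributes nothing to the Abramov--Rokhlin formula. The compact extension by $\theta$ adds no entropy either, so $\h(\bY\ltimes_\s\bX)=\h(\bY)$.

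\subsection{Informative cubes}

Let $\cP$ be a finite partition of entropy $h>h'>0$ for an ergodic $\Z^d$-action. Let $\mathcal C$ be a finite family of $L$-cubes, ordered lexicographically. Call $C\in\mathcal C$ \textbf{informative} for $x$ if the conditional probability of $\cP^C(x)$, given the names of $x$ on the earlier members of $\mathcal C$, is at most $\exp(-h'L^d)$.

\begin{lem}\label{lem:informative}
\emph{(a)} Prescribe names on $q$ members of $\mathcal C$. The probability that $x$ has these names, and that all $q$ cubes are informative, is at most $\exp(-h'qL^d)$.

\emph{(b)} The probability that $C$ is informative tends to $1$ as $L\to\infty$, uniformly in $C$ and $\mathcal C$.
\end{lem}

\begin{proof}
Part (a) follows by conditioning on the cubes in order.

For (b), let $i$ and $i_0$ be the conditional and unconditional information functions of $\cP^C$. Conditioning on all lexicographically earlier $L$-cubes would give entropy $hL^d$, so $\E i\geq hL^d$. Also $\E e^{i-i_0}\leq1$, whence $\E(i-i_0)^+\leq1$. Since $i_0/L^d\to h$ in $L^1$, we get $\E(i-hL^d)^+=o(L^d)$. The mean of $i-hL^d$ is non-negative, so its negative part obeys the same bound.
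\end{proof}

\section{A common extension of the two systems}\label{sec:common}

Until the end of Section~\ref{sec:main} we assume the hypotheses of Theorem D, and write $\tau:=\s^{(1)}$, $\s:=\s^{(2)}$ and $d:=d_2$. For lattice actions, the steps concerning fractional positions are simply omitted.

\subsection{Two clocks}

For $c\in(0,1)$, we may divide a cocycle by $c$ and replace $T^v$ by $T^{cv}$. This preserves the skew product, the hypotheses, and the product of entropy and volume. An ergodic action has countably many eigenvalues, so a suitable $c$ makes both lattice subactions ergodic. We also take $\bX_1$ to be a jointly continuous action on a compact metric space, as in~\cite[Theorem 3.4]{Aus14}.

Let $\Phi$ be the factor map between the induced systems. Let $\Omega_0$ be the tower over the system induced on $A_1$ whose height above $z$ is the return time of $\Phi(z)$ to $A_2$. This tower has a factor map $(y_2,x_2)$ onto $\bZ_2$. Write $(y_1,x_1)\in A_1$ for the foot of the current column. Adjoining $\theta$ for the cocycle $\s$ gives a p.-p.\ system $(\Omega,\PP,R)$, on which $s_t$ and $\xi$ are defined as in Subsection~\ref{subs:lattice}.

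Some induced system of $\bY_1$ is isomorphic to an induced system of $\bY_0$, a Bernoulli shift or an irrational rotation. Let $y_0\in Y_0$ be the image of the last visit of $y_1$ to the inducing set, at or before time zero. Let $\ell\in\Z_{\geq0}^2$ record the time since that visit and the level in $\Omega_0$. The following properties are immediate from the construction and the ergodic theorem.
\begin{itemize}
\item[(C1)] The point $y_1$ is a function of $(y_0,\ell)$, and the point of $\Omega_0$ is a function of $(y_0,x_1,\ell)$.
\item[(C2)] The laws of $y_0$ and $(y_1,x_1)$ are absolutely continuous with respect to $\nu_0$ and $\nu_1\otimes\mu_1$.
\item[(C3)] There are non-decreasing integer cocycles $\kappa^0,\kappa^1$ over $R$ such that
\[y_i\circ R^t=S_i^{\kappa^i_t}y_i\quad(i=0,1),\qquad x_1\circ R^t=T^{u_t}x_1,\quad\text{where }u_t:=\tau_{\kappa^1_t}(y_1).\]
Almost surely $\kappa^i_t/t\to\lambda_i$, with constants $\lambda_1=\lambda$ and $\lambda_0\in(0,\infty)$.
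\end{itemize}
For an integrable $f\geq0$ on $Y_i$ we have the Kac formula
\begin{equation}\label{eq:kac}
\E\sum_{a\in[0;\kappa^i_1)}f(S_i^ay_i)=\lambda_i\int f\,d\nu_i.
\end{equation}
Indeed, by (C2) and (C3) the Birkhoff averages of the non-negative variable on the left converge a.s.\ to the right-hand side.

Collect these cocycles into one:
\[w_t:=(\kappa^0_t,\kappa^1_t,u_t,s_t)\in\R^D,\qquad D:=2+d_1+d.\]
Note that $\log^+|u_1|\leq\log^+\kappa^1_1+\max_{a<\kappa^1_1}\log^+|\tau(S_1^ay_1)|$, and that $s_t=0$ implies $|\s_t|\leq1$. So \eqref{eq:kac} and our hypotheses give
\begin{equation}\label{eq:w}
\E(\log^+|w_1|)^p<\infty,\qquad\sum_{t\in[0;n)}\PP\{s_t=0\}=O(n^{1-\gamma}).
\end{equation}

\subsection{Local decoding}

Fix a finite partition $\cP$ of $X_2$, and call $\cP(T^z\xi)$ the \textbf{colour} of $z\in\Z^d$. A finite partition of $Y_0$ is \textbf{basic} if it depends only on the time-zero coordinate (in the Bernoulli case) or consists of arcs (in the rotation case).

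\begin{lem}\label{lem:decode}
Let $\delta>0$. For every sufficiently large $L$ there are a \textbf{label} $e:\Omega\to\mathcal E$ with $|\mathcal E|\leq\exp(\delta L^d)$, a finite partition $\cQ$ of $X_1$, and an $\eta<1/3$ with $1/\eta\in\mathbb N$, which have the following property.

For every $g$ there are a basic partition $\cP_0$, an $r\in\mathbb N$, maps $F$ and $\Psi$, and a set $\Omega^{\rm good}$ of probability greater than $1-\delta^2$ on which, writing $W:=\cP_0^{[-r,r]}(y_0)$,
\begin{itemize}
\item[\emph{(a)}] $\cP^{[-L,L]^d}(\xi)=F(e,W,\cQ(x_1))$;
\item[\emph{(b)}] $\cQ(T^vx_1)=\cQ(x_1)$ whenever $|v|\leq3\eta$;
\item[\emph{(c)}] $|\tau_a(y_1)-\Psi(a,e,W)|\leq\eta$ for all integers $a$ with $|a|\leq g$.
\end{itemize}
\end{lem}

\begin{proof}
We discard five events, each of probability less than $\delta^2/5$. First, restrict $\ell$ to a finite set.

Choose $\zeta>0$ so small that there are at most $\exp(\delta L^d/2)$ ways to change a proportion at most $\zeta$ of the colours in $[-L,L]^d$. Let $\theta'$ be $\theta$ rounded to a finite grid. Since $\mu_2\{\cP(T^vx)\neq\cP(x)\}\to0$ as $v\to0$, we can fix this grid, independently of $L$, so that each site has different colours under $\xi$ and $T^{-\theta'}x_2$ with probability less than $\zeta\delta^2/5$. Second, discard the event that the two colourings of $[-L,L]^d$ differ in a proportion greater than $\zeta$.

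Let $e$ consist of $\ell$, $\theta'$ and the list of these differences, with a dummy value on the discarded events. Then $|\mathcal E|\leq\exp(\delta L^d)$ for large $L$.

By (C1), for fixed $\ell$ and $\theta'$ the colouring from $T^{-\theta'}x_2$ is a finite-valued function of $(y_0,x_1)$. Outside a third event it is therefore a function of $(W,\cQ(x_1))$, provided $\cP_0$ and $\cQ$ are fine enough and $r$ is large enough. This gives (a). We may choose $\cQ$ with $\mu_1$-null boundaries. Continuity of the action and (C2) then give (b) for small $\eta$, outside a fourth event.

Finally, $(\tau_a(y_1))_{|a|\leq g}$ is a function of $(y_0,\ell)$. Refining $\cP_0$ and increasing $r$, which preserves (a), gives (c) outside a fifth event.
\end{proof}

\section{Discrete Cantor sets}\label{sec:cantor}

The next lemma plays the part of~\cite[Section 8]{Aus14}, but uses only \eqref{eq:w}. Choose $1/p<\alpha<\beta<\gamma$, and then integers $\Lambda,b\geq2$ with $\Lambda^\beta<b<\Lambda^\gamma$. Given $L$, put
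\[m:=\lceil L^{d/\beta}\rceil,\qquad m_j:=m\Lambda^j,\qquad\Delta_j:=\exp(2m_j^\alpha).\]
Split a sequence of length $b^J$ into consecutive \textbf{$j$-groups} of $b^j$ terms, for each $j\leq J$. Let $\cT_J$ be the set of such sequences in $\Z^D$ whose first term has norm at most $\Delta_J$ and whose $j$-groups have diameter at most $\Delta_j$ for $1\leq j\leq J$.

\begin{lem}\label{lem:cantor}
Let $\delta>0$ and let $L$ be sufficiently large. Given $n>m$, let $J$ be minimal with $m_J\geq n$, and put $k:=b^J$, so that $k\geq(n/m)^\beta$. Then:
\begin{itemize}
\item[\emph{(a)}] $|\cT_J|\leq\exp(\delta kL^d)$;
\item[\emph{(b)}] with probability at least $1-\delta$, every $A\subseteq[0;n)$ with $|A|>\delta n$ contains times $t_1,\dots,t_k$ such that the points $s_{t_i}$ lie in distinct $L$-cubes and $(\lfloor w_{t_i}\rfloor)_{i\leq k}\in\cT_J$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Specify the first term of the sequence. Then, for $j=J,\dots,1$, specify the first term of each remaining $(j-1)$-group relative to that of its $j$-group. This gives
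\[\log|\cT_J|\leq D\sum_{j=1}^Jb^{J-j+1}\log(3\Delta_j)\leq Ck\,m^\alpha\sum_{j\geq1}(\Lambda^\alpha/b)^j,\]
with $C$ independent of $L$ and $n$. The series converges, and $m^\alpha=o(L^d)$.

(b) A \textbf{$j$-block} is an interval $[im_j;(i+1)m_j)$. A \textbf{$0$-tree} is a single time. For $j\geq1$, a \textbf{$j$-tree} is a union of $b$ many $(j-1)$-trees which lie in one $j$-block and on which $s$ visits disjoint families of $L$-cubes. For a $j$-block $I$, let $N(I)$ be the largest number of times in $I$ that $s$ spends in any $b^j$ of the $L$-cubes.

We claim that if a subset $A$ of a $j$-block $I$ contains no $j$-tree, then
\begin{equation}\label{eq:defect}
|A|\leq\sum_{i=1}^j\ \sum_{i\text{-blocks }I'\subseteq I}N(I').
\end{equation}
Take a maximal family of $(j-1)$-trees in $A$ that visit disjoint families of cubes. It has fewer than $b$ members, so it visits fewer than $b^j$ cubes. Delete from $A$ all times spent in those cubes; there are at most $N(I)$ of them. The remainder contains no $(j-1)$-tree. It is empty if $j=1$, and otherwise we apply induction in each $(j-1)$-block. This proves \eqref{eq:defect}.

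The times counted by $N(I)$ are spent at no more than $b^jL^d$ sites. By Cauchy--Schwarz,
\[N(I)^2\leq b^jL^d\,\#\{(t,t')\in I^2:s_t=s_{t'}\}.\]
By \eqref{eq:w}, the last count has mean $O(m_j^{2-\gamma})$. Therefore
\[\E N(I)\leq Cm_j\,(L^dm^{-\gamma})^{1/2}(b\Lambda^{-\gamma})^{j/2}.\]

Call a $j$-block \textbf{wild} if $|w_1\circ R^t|>\exp(m_j^\alpha)$ for some $t$ in it. By \eqref{eq:w}, this has probability at most $Cm_j^{1-\alpha p}$. On a block that is not wild, $\lfloor w_t\rfloor$ has diameter at most $m_j\exp(m_j^\alpha)+1$, which is at most $\Delta_j$ for large $L$.

Now take $I=[0;m_J)$, and note that $m_J<\Lambda n$. Add to the right side of \eqref{eq:defect} the number of times in $I$ that lie in a wild block of some level $1\leq j\leq J$. The total has mean at most
\[C\Lambda n\sum_{j\geq1}\Big((L^dm^{-\gamma})^{1/2}(b\Lambda^{-\gamma})^{j/2}+m_j^{1-\alpha p}\Big),\]
which is less than $\delta^2n$ for large $L$. So with probability at least $1-\delta$ the total is at most $\delta n$. On that event, every $A$ with $|A|>\delta n$ contains a $J$-tree that avoids all wild blocks. List its times subtree by subtree. Since $w_0=0$, the resulting sequence lies in $\cT_J$.
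\end{proof}

\section{Base names and the scenery}\label{sec:info}

\begin{lem}\label{lem:info}
Let $\cP_0$ be basic and $\Gamma\subseteq\Z^d$ finite. Put
\[B:=\cP_0^{[0;\kappa^0_n)}(y_0),\qquad U:=\cP^\Gamma(\xi).\]
Then $\mathrm I(B;U)\leq Cn^{1/p}$, where $C$ depends on neither $n$ nor $\Gamma$.
\end{lem}

\begin{proof}
Let $B_j:=B\circ R^{jn}$ and $U_j:=U\circ R^{jn}$, and let $\bar h(B)$ and $\bar h(U)$ be the entropy rates of these stationary sequences. For every $K$,
\[K\,\mathrm H(B\mid U)\geq\mathrm H\big((B_j)_{j<K}\mid(U_j)_{j<K}\big)\geq\mathrm H\big((B_j)_{j<K}\big)-\mathrm H\big((U_j)_{j<K}\big).\]
Hence
\begin{equation}\label{eq:info}
\mathrm I(B;U)\leq\big(\mathrm H(B)-\bar h(B)\big)+\bar h(U).
\end{equation}

\step{The base.} Since $\E\kappa^0_n=\lambda_0n$, the length of $B$ has entropy $O(\log n)$. For a rotation there are at most $|\cP_0|\,a$ words of length $a\geq1$, so $\mathrm H(B)=O(\log n)$.

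For a Bernoulli shift, let $H:=\mathrm H_{\nu_0}(\cP_0)$. Gibbs' inequality, conditionally on the length, and \eqref{eq:kac} give
\[\mathrm H(B)\leq O(\log n)+\E\sum_{a\in[0;\kappa^0_n)}-\log\nu_0\big(\cP_0(S_0^ay_0)\big)=O(\log n)+\lambda_0nH.\]
On the other hand, $B_0,\dots,B_{K-1}$ spell the first $(\lambda_0n+o(1))K$ letters of the name of $y_0$. By (C2) and the Shannon--McMillan theorem, for any $c<\lambda_0nH$ the largest probability of a set of $e^{cK}$ values of this tuple tends to $0$. So $\bar h(B)\geq\lambda_0nH$. In both cases the bracket in \eqref{eq:info} is $O(\log n)$.

\step{The scenery.} The tuple $(U_j)_{j<K}$ is determined by the increments $s_n\circ R^{jn}$, $j<K$, and the colours on $\bigcup_{j<K}(s_{jn}+\Gamma)$. By \eqref{eq:rec}, this union has expected size $o(K)$. Thus $\bar h(U)\leq\mathrm H(s_n)$.

Gibbs' inequality with weights proportional to $(1+|z|)^{-2d}$ gives $\mathrm H(s_n)\leq C+2d\,\E\log(1+|s_n|)$. Finally,
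\[\E\log(1+|s_n|)\leq\log n+\E\max_{t<n}\log(1+|s_1\circ R^t|)\leq\log n+\big(n\,\E\log^p(1+|s_1|)\big)^{1/p}.\qedhere\]
\end{proof}

\section{Proof of the range inequality}\label{sec:main}

\begin{proof}[Proof of Theorem D]
It suffices to prove the inequality with $7\delta$ in place of $\delta$, for all small $\delta$.

\step{Step 1: Choice of parameters.} Choose $h'\in(h_2,\h(\bX_2))$ and a finite partition $\cP$ of $X_2$ with entropy greater than $h'$. Assume that $h'-4\delta>h_2$ and $\eps+9\delta<\eps'$. Make the following choices in order.
\begin{itemize}
\item Take $L$ so large that Lemmas~\ref{lem:decode} and~\ref{lem:cantor} apply, that an $L$-cube fails to be informative with probability less than $\delta^2$, and that
\begin{equation}\label{eq:L}
(h'-4\delta)L^d\geq h_2(L+2L_0+1)^d.
\end{equation}
This fixes $e$, $\cQ$, $\eta$ and the numbers $\Delta_j$.

\item Take $j_0\geq1$ with $\eta^{-d_1}\leq\exp(\delta b^{j_0})$. Apply Lemma~\ref{lem:decode} with $g=\Delta_{j_0}$ to obtain $\cP_0$, $r$, $F$, $\Psi$ and $\Omega^{\rm good}$.

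\item Call $[iM;(i+1)M)$ \textbf{steady} if $\kappa^1_{(i+1)M}-\kappa^1_{iM}\geq(1-\delta)\lambda M$, and the points $\tau_a(y_1)$ with $\kappa^1_{iM}\leq a\leq\kappa^1_{(i+1)M}$ form a set of diameter at most $K$. Take $M$ and then $K$ so that this has probability greater than $1-\delta^2$.

\item The \textbf{pattern} of $x\in X_1$ on an $L_1$-cube lists $\cQ(T^vx)$ for all $v\in\eta\Z^{d_1}$ within distance $1$ of that cube. Apply the Shannon--McMillan theorem to the join of the translates of $\cQ$ by $\eta\Z^{d_1}\cap[0,1)^{d_1}$. Since $\h(\bX_1)<h_1$, it gives at most $\exp(h_1L_1^{d_1})$ \textbf{typical} patterns, whose total measure tends to $1$ as $L_1\to\infty$.

Call an integer $a$ typical if $x_1$ has a typical pattern on every $L_1$-cube within distance $K$ of $\tau_a(y_1)$. Under $\nu_1\otimes\mu_1$, the probability of this tends to $1$ uniformly in $a$. By Markov's inequality and (C2) we can fix $L_1$ so that, for every $n_1$, with $\PP$-probability at least $1-\delta$ all but $\delta n_1$ elements of $[0;n_1)$ are typical. Put $L':=L_1+K$.
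\end{itemize}

Now let $n$ be large, let $n_1:=\lfloor\lambda n\rfloor$, and let $J\geq j_0$ and $k$ be as in Lemma~\ref{lem:cantor}. Let $\mathcal C$ be the family of $L$-cubes that meet $[-2\Delta_J,2\Delta_J]^d$; informativeness refers to this family and to $\xi$. Let $B$ and $U$ be as in Lemma~\ref{lem:info}, with $\Gamma$ the set of lattice points in these cubes.

\step{Step 2: Short messages rarely describe the scenery.} For $q$ a positive multiple of $k$, a \textbf{message of size $q$} consists of:
\begin{enumerate}
\item $q/k$ members of $\cT_J$, so $q$ points $(a^0,a^1,u,s)$ in all;
\item a label in $\mathcal E$ for each point;
\item an element of $\eta\Z^{d_1}\cap[0,1)^{d_1}$ for each $j_0$-group;
\item a typical pattern for each $L_1$-cube that contains the $u$-coordinate of one of the points.
\end{enumerate}
We require the number $N$ of cubes in item 4 to satisfy
\begin{equation}\label{eq:short}
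h_1L_1^{d_1}N\leq(h'-4\delta)qL^d.
\end{equation}
Each of items 1--3 can be chosen in at most $\exp(\delta qL^d)$ ways. So there are at most $\exp((h'-\delta)qL^d)$ messages of size $q$.

A message and a value of $B$ are decoded as follows. Consider a point $(a^0,a^1,u,s)$ with label $e$. Let $W$ be the subword of $B$ of radius $r$ centred at $a^0$. Let stars denote the same data for the first point of its $j_0$-group, and let $\varphi$ be the entry of that group in item 3. Round
\[u^*+\varphi+\Psi(a^1-a^{1*},e^*,W^*)\]
to a nearest point $\hat u\in\eta\Z^{d_1}$. Read the cell $Q\in\cQ$ at $\hat u$ from the pattern on the cube containing $u$. Translate the colouring $F(e,W,Q)$ by $s$, and restrict it to the $L$-cube containing $s$. The message is void if any of these operations is undefined, or if the $q$ resulting $L$-cubes are not distinct. Otherwise it prescribes the colours on $q$ members of $\mathcal C$.

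Let $\mathcal M$ be the event that, for some non-void message, the prescribed colours agree with $U$ and all $q$ cubes are informative. This event depends only on $(B,U)$. If $B$ and $U$ were independent, Lemma~\ref{lem:informative}(a) would bound its probability by
\[\sum_{q\in k\mathbb N}\exp(-\delta qL^d)\leq2\exp(-\delta kL^d).\]
The data-processing inequality for relative entropy therefore gives
\[\mathrm I(B;U)\geq\PP(\mathcal M)\,(\delta kL^d-\log2)-\log2.\]
Since $k\geq(n/m)^\beta$ and $\beta>1/p$, Lemma~\ref{lem:info} shows that $\PP(\mathcal M)\to0$ as $n\to\infty$.

\step{Step 3: Finding many usable times.} Choose a set attaining the minimum in $V^{(1)}_{n_1}(\eps+\delta,L')(y_1)$, and let $A$ consist of its typical elements. Call $t\in[0;n)$ \textbf{usable} at $\omega\in\Omega$ if:
\begin{itemize}
\item[i)] $R^t\omega\in\Omega^{\rm good}$;
\item[ii)] the $L$-cube containing $s_t$ is informative, if it belongs to $\mathcal C$;
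\item[iii)] $r\leq\kappa^0_t<\kappa^0_n-r$;
\item[iv)] $t$ lies in a steady interval $[iM;(i+1)M)\subseteq[0;n)$ for which $[\kappa^1_{iM};\kappa^1_{(i+1)M})$ meets $A$.
\end{itemize}

Recall that $\xi$ is independent of $(s_t)$. By Markov's inequality, outside an event of probability $3\delta$, conditions (i), (ii) and steadiness each exclude at most $\delta n+o(n)$ times. By (C3), condition (iii) excludes $o(n)$ times.

Outside a further event of probability $\delta$ we have $|A|\geq(1-\eps-2\delta)n_1$. The steady intervals that fail (iv) correspond to disjoint subsets of $[0;\kappa^1_n)\setminus A$, each of size at least $(1-\delta)\lambda M$. So they contain at most
\[\frac{(\eps+2\delta)n+o(n)}{1-\delta}\leq(\eps+4\delta)n+o(n)\]
times. Thus, with probability at least $1-5\delta-o(1)$, at least $(1-\eps-8\delta)n$ times are usable, the conclusion of Lemma~\ref{lem:cantor}(b) holds, and $\mathcal M$ fails. Work on this event.

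\step{Step 4: Comparing the ranges.} Apply Lemma~\ref{lem:cantor}(b) to the usable times. Delete all times spent in the $k$ cubes obtained, and repeat until at most $\delta n$ usable times remain. This selects $q\geq k$ times in distinct $L$-cubes, and these cubes contain $s_t$ for at least $(1-\eps')n$ times $t$. Since $|\s_t-s_t|<1$,
\begin{equation}\label{eq:V2}
V^{(2)}_n(\eps',L_0)\leq q(L+2L_0+1)^d.
\end{equation}
Let $N$ be the number of $L_1$-cubes containing $u_t$ for some selected $t$. By (iv), each is within distance $K$ of $\tau_a(y_1)$ for some $a\in A$. So each carries a typical pattern of $x_1$, and
\begin{equation}\label{eq:V1}
L_1^{d_1}N\leq V^{(1)}_{n_1}(\eps+\delta,L')(y_1).
\end{equation}

Suppose that \eqref{eq:short} held for these $q$ and $N$. Form a message from the points $\lfloor w_t\rfloor$ and labels $e\circ R^t$ at the selected times, the fractional part of $u_{t^*}$ rounded down to $\eta\Z^{d_1}$ for the first time $t^*$ of each $j_0$-group, and the true patterns of $x_1$.

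Within a $j_0$-group we have $|\kappa^1_t-\kappa^1_{t^*}|\leq\Delta_{j_0}$ and
\[u_t=u_{t^*}+\tau_{\kappa^1_t-\kappa^1_{t^*}}(y_1\circ R^{t^*}).\]
Lemma~\ref{lem:decode}(c) therefore gives $|\hat u-u_t|\leq3\eta$. By part (b) of that lemma the decoded cell is $\cQ(x_1\circ R^t)$, and by part (a) the decoded colours are correct. The cubes are informative by (ii). So $\mathcal M$ would occur, which we have excluded.

Hence \eqref{eq:short} fails. Together with \eqref{eq:L}, \eqref{eq:V2} and \eqref{eq:V1}, this gives
\begin{equation}\label{eq:pathwise}
\PP\Big\{h_2V^{(2)}_n(\eps',L_0)(y_2)\leq h_1V^{(1)}_{n_1}(\eps+\delta,L')(y_1)\Big\}\geq1-5\delta-o(1).
\end{equation}

\step{Step 5: Returning to the invariant measure.} The law of $y_2$ is $\nu_2$, but that of $y_1$ is only absolutely continuous with respect to $\nu_1$. By the $L^1$ ergodic theorem, for some $i_0$ the average of the laws of $S_1^iy_1$, $i\in[0;i_0)$, is within $\delta$ of $\nu_1$ in total variation. Shifting a set of times shows that
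\[V^{(1)}_{n_1}(\eps+\delta,L')(y)\leq V^{(1)}_{n_1}(\eps,L')(S_1^iy)\qquad\text{for }0\leq i\leq\delta n_1.\]
So for large $n$ and all $v$,
\[\PP\big\{h_1V^{(1)}_{n_1}(\eps+\delta,L')(y_1)>v\big\}\leq\nu_1\big\{h_1V^{(1)}_{n_1}(\eps,L')>v\big\}+\delta.\]
Combining this with \eqref{eq:pathwise} completes the proof.
\end{proof}

\section{Completion of the proofs}\label{sec:conseq}

\subsection{General bases}

\begin{proof}[Proof of Theorem A]
Let $v_n(\eps,L)$ be the least $v$ with $\nu\{V_n(\eps,L)>v\}\leq\eps$, and put
\[\rho(\eps):=\sup_L\,\limsup_{n\to\infty}\frac{v_n(\eps,L)}{a_n},\qquad0<\eps<1.\]
This function is non-increasing. It is finite by (R3), and positive by (R2) and Lemma~\ref{lem:range}(a).

We may assume that $\h(\bX_1)<\infty$ and $\h(\bX_2)>0$. Apply Theorem D with $\lambda=1$ and $\delta=\eps'-\eps$. It gives $h_2v_n(\eps',L_0)\leq h_1v_n(\eps,L')$ for large $n$, and hence
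\[h_2\,\rho(\eps')\leq h_1\,\rho(\eps)\qquad\text{whenever }\eps<\eps'.\]
Letting $\eps'$ decrease to a continuity point $\eps$ of $\rho$, we obtain $h_2\leq h_1$. This holds for all $h_1>\h(\bX_1)$ and $0<h_2<\h(\bX_2)$, which proves the first assertion.

Both skew products have entropy $\h(\bY)$, by Subsection~\ref{subs:lattice}. If this is finite and positive, Abramov's formula shows that any Kakutani equivalence between them has speed $1$. The first assertion then applies in both directions.
\end{proof}

\begin{proof}[Proof of Corollary E]
Suppose that $\bZ_2:=\bY\ltimes_\s\bX$ is loosely Bernoulli. Apply Theorem D to the identity map, with $\bY_1=\bZ_2$, $\s^{(1)}=0$ and a one-point fibre. Then $V^{(1)}_n(\eps,L')$ is constant, whereas $V^{(2)}_n(\eps',1)\to\infty$ in probability by Lemma~\ref{lem:range}(a). This is a contradiction.
\end{proof}

\subsection{Gibbs pairs}

We use four standard facts about a Gibbs pair.
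\begin{itemize}
\item[(G1)] The base is Bernoulli. For each $\delta>0$ there is a $g$ such that, given the negative coordinates, the law of the coordinates from $g$ onwards has density in $[1-\delta,1+\delta]$ with respect to its unconditional law~\cite[Chapter 1]{Bow08}.
\item[(G2)] Up to bounded coboundaries, $\s$ equals a H\"older function $\s^-$ of the non-positive coordinates, and also a H\"older function $\s^+$ of the non-negative coordinates~\cite[Lemma 1.6]{Bow08}.
\item[(G3)] If $d=1$, then $\E(\max_{t<n}\s_t-\min_{t<n}\s_t)\sim\sqrt{8\Sigma n/\pi}$. This follows from the invariance principle and a maximal inequality; see~\cite[Subsection 3.4 and Lemma 8.2]{Aus14}.
\item[(G4)] With $\phi_\Sigma$ the Gaussian density of covariance $\Sigma$,
\[\lim_{L\to\infty}\limsup_{t\to\infty}\sup_z\Big|\,t^{d/2}(2L)^{-d}\nu\{|\s_t-z|\leq L\}-\phi_\Sigma(z/\sqrt t)\Big|=0.\]
\end{itemize}
Fact (G4) needs no aperiodicity. It comes from the spectral expansion of the characteristic function of $\s_t$ near the origin~\cite{GH88,AD01}, by Fourier inversion against majorants and minorants of a large cube whose transforms are supported near the origin.

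Set $a_n:=\sqrt n$ and $\varrho:=\sqrt{8\Sigma/\pi}$ if $d=1$. Set $a_n:=n/\log n$ for $n\geq3$ and $\varrho:=2\pi\sqrt{\det\Sigma}$ if $d=2$.

\begin{prop}\label{prop:gibbs}
For a Gibbs pair:
\begin{itemize}
\item[\emph{(a)}] $\limsup_n\E V_n(0,L)/a_n\leq\varrho$ for every $L$;
\item[\emph{(b)}] for every $\varrho'<\varrho$ there are $\eps,L,M>0$ with $\liminf_n\E\min\{V_n(\eps,L)/a_n,M\}>\varrho'$.
\end{itemize}
\end{prop}

\begin{proof}
A bounded coboundary changes $L$ only by a bounded amount, so assume that $\s=\s^-$. Let $t_z$ be the first $t\geq0$ with $|\s_t-z|\leq L$. Then
\[r_n(L):=\E V_n(0,L)=\int\nu\{t_z<n\}\,dz.\]
Fix a small $\delta>0$, and take $g$ from (G1). The event $\{t_z=t\}$ and the position $\s_t$ depend only on coordinates before $t$. By (G2) there is a $C=C(g)$ such that
\begin{equation}\label{eq:restart}
\big|\s_{t+g+a}-\s_t-\s^+_a\circ S^{t+g}\big|\leq C\qquad\text{for all }t,a\geq0.
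\end{equation}
So from time $t_z+g$ the increments follow, within distance $C$, a copy of $\s^+$ whose conditional law has density in $[1-\delta,1+\delta]$.

\step{Step 1: The full range.} We prove (a), and also that $\liminf_nr_n(L)/a_n\to\varrho$ as $L\to\infty$. For $d=1$ both follow from (G3). For $d=2$ we use the first-entrance argument of Dvoretzky and Erd\H os~\cite{DE51}. Note that $\phi_\Sigma(0)=1/\varrho$.

For any $n'$ and $L'$, the number of $t<n'$ with $|\s_t-z|\leq L'$ has integral $n'(2L')^2$ over $z$. Estimate its mean by conditioning at $t_z$ and using \eqref{eq:restart} and (G4). Taking $n'=n$ and $L'=L$ gives, for large $L$ and then large $n$,
\[n(2L)^2\leq r_n(L)\,(1+\delta)^2(2L+2C)^2\,\frac{\log n}{\varrho}.\]
Taking $n'=n+g+\lfloor\delta n\rfloor$ and $L'=L_2+L+C$ gives, for any $L$, large $L_2$ and then large $n$,
\[n'(2L_2+2L+2C)^2\geq r_n(L)\,(1-\delta)^2(2L_2)^2\,\frac{\log(\delta n)}{\varrho}.\]
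These inequalities prove both claims.

\step{Step 2: The essential range.} Let $m:=\lfloor\delta n\rfloor$ and $k:=\eta n/a_n$, where $\eta>0$ is small. Let $N$ count the $a<m$ with $|\s^+_a|\leq1$. If $t<m$ and $N\circ S^t<k$, then fewer than $k$ visits of $\s^+$ to the $1$-cube containing $\s^+_t$ occur in $[t;m)$. Each cube accounts for at most $k$ such times $t$. By stationarity and (a),
\[m\,\nu\{N<k\}\leq k\cdot O(a_n).\]
Choose $\eta$ so that $\nu\{N<k\}\leq\delta$ for all large $n$.

Put $L':=L+C+1$. Let $H$ be the set of $z$ that lie within distance $L'$ of $\s_t$ for at least $k$ times $t<n$. Conditioning at $t_z$ gives
\[\E\,\vol(H)\geq(1-2\delta)\,r_{\lfloor(1-2\delta)n\rfloor}(L).\]
Always $\vol(H)\leq(2L')^dn/k=Ma_n$, where $M:=(2L')^d/\eta$. The same count shows that deleting $\eps n$ times uncovers a subset of $H$ of volume at most $\eps Ma_n$. Hence
\[\min\{V_n(\eps,L'),Ma_n\}\geq\vol(H)-\eps Ma_n.\]
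Taking $\delta$ small, $L$ large and finally $\eps$ small proves (b).
\end{proof}

\begin{proof}[Proof of Theorem B]
Condition (R1) holds because $\s$ is bounded. Condition (R2) follows from (G4), and (R3) from Proposition~\ref{prop:gibbs}(a).

Now let $\bZ_2$ be a factor of $\bZ_1$ at speed $\lambda$, allowing $d_1\leq d_2$, and assume that $\h(\bX_1)<\infty$ and $\h(\bX_2)>0$. Given $\varrho'<\varrho_2$, take $\eps',L_0,M$ from Proposition~\ref{prop:gibbs}(b) for the second pair. Integrate Theorem D over $0<v<h_2Ma^{(2)}_n$, and apply Proposition~\ref{prop:gibbs}(a) to the first pair. This gives
\[h_2\varrho'\leq h_1\varrho_1\lim_n\frac{a^{(1)}_{\lfloor\lambda n\rfloor}}{a^{(2)}_n}+\delta h_2M\]
for every $\delta>0$. If $d_1=d_2=d$ then the limit is $\lambda^{d/2}$, which proves the stated inequality. If $d_1<d_2$ then the limit is $0$, which is a contradiction.

For a Kakutani equivalence, Abramov's formula gives $\lambda=\h(\bY_2)/\h(\bY_1)$. Applying the above in both directions proves the last assertion.
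\end{proof}

Corollary C follows: the functions $\sin(2\pi(A^tx)_1)$, $t\in\Z$, are orthogonal, so $\Sigma=r^2/2$.

\section{Counterexamples}\label{sec:counter}

Let $\beta$ now denote the cocycle of simple random walk over its Bernoulli shift $\bY_0$. We use Ornstein's theorems~\cite{Orn74}: entropy classifies Bernoulli shifts, and the Bernoulli property passes to factors, $\bar d$-limits and increasing unions of factors.

\begin{ex}[The base]\label{ex:base}\upshape
Let $\bX_\infty$ be a Bernoulli shift of infinite entropy. The system $\bY:=\bY_0\ltimes_\beta\bX_\infty$ is a K-automorphism~\cite{Mei74} of entropy $\log2$, and $\beta$ is a regular cocycle over it. For every Bernoulli shift $\bX$,
\[\bY\ltimes_\beta\bX\cong\bY_0\ltimes_\beta(\bX_\infty\times\bX)\cong\bY.\]
So Theorem A fails over K-automorphisms.\hfill$\lhd$
\end{ex}

\begin{ex}[The range]\upshape
The cocycle $(\beta,0):Y_0\to\Z^2$ satisfies (R1) and (R2) with $a_n=\sqrt n$. Every non-trivial Bernoulli action of $\Z^2$ restricts on $\Z\times\{0\}$ to $\bX_\infty$, so all these fibres give isomorphic skew products. Thus (R3) cannot be omitted.\hfill$\lhd$
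\end{ex}

The last example shows that an invariance principle cannot replace the bound on returns.

\begin{prop}\label{prop:donsker}
Let $\bX_1,\bX_2$ be any two ergodic p.-p.\ transformations. There are a Bernoulli system $\bY$ of finite entropy and an integrable $\s:Y\to\Z$ such that $(\s_{\lfloor nt\rfloor}/\sqrt n)_{0\leq t\leq1}$ converges in law to standard Brownian motion, and $\bY\ltimes_\s\bX_1\cong\bY\ltimes_\s\bX_2$.
\end{prop}

\begin{proof}
\emph{Step 1: The construction.}\quad For each fibre fix increasing finite partitions $\cP_k$ that generate its $\s$-algebra. For $k=2,3,\dots$, put $D_k:=2\sum_{2\leq j<k}m_j$ and choose the following integers in order.
\begin{itemize}
\item Take $n_k>(kD_k)^2$, increasing in $k$, and put $\ell_k:=4^kn_k$.
\item Let $W_k(x)$ be the $\cP_k$-name of $x$ on $[-\ell_k-D_k,\ell_k+D_k]$. By the mean ergodic theorem, take $M_k$ so that, for $J$ uniform on $[0;M_k)$, the law of $W_k(T^Jx)$ is within $4^{-k}$ of the $\mu$-law of $W_k$ in total variation, on average over $x$, for both fibres.
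\item Take a multiple $m_k\geq M_k^2$ of $\ell_k$.
\end{itemize}

Let $\bY$ be the product of $\bY_0$ and two further Bernoulli shifts for each level $k$. In the first, fix a Rokhlin tower of height $m_k$ and measure $1/k$, and call a passage through it a \textbf{$k$-epoch}. Use the second to give each $k$-epoch $e$ an independent uniform variable $J_e\in[0;M_k)$.

Cut each $k$-epoch into pieces of length $\ell_k$. If $t$ lies in a piece starting at $t'$ of a $k$-epoch $e$ starting at $t_e$, put
\[f_k\circ S^t:=J_e-(\beta_{t'}-\beta_{t_e}).\]
Put $f_k:=0$ outside the $k$-epochs, and define
\[\s:=\beta+\sum_{k\geq2}(f_k\circ S-f_k).\]
We have $|f_k|\leq2m_k$. The function $f_k$ can change only at \textbf{$k$-breaks}, meaning the last time of a piece or the time just before an epoch. These have density at most $2/\ell_k$. Moreover,
\[\|f_k\circ S-f_k\|_1\leq\ell_k^{-1/2}+3m_k^{-1/2}.\]
So $\s$ is integrable with mean zero, and hence recurrent.

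\step{Step 2: The invariance principle.} It suffices to show that $\max_{t\leq n}|\s_t-\beta_t|=o(\sqrt n)$ in probability. Let $n_k\leq n<n_{k+1}$. The levels below $k$ contribute at most $2D_k\leq2\sqrt n/k$. The levels above $k$ contribute nothing, except with probability $\sum_{j>k}2n/\ell_j=o(1)$.

If $n\leq\sqrt k\,m_k$, then $[0,n]$ meets a $k$-epoch with probability at most $2/\sqrt k$. Otherwise $|f_k|$ is bounded on $[0,n]$ by $\sqrt{m_k}$ plus the largest increment of $\beta$ over at most $m_k$ steps within $[-n,n]$. Since $m_k<n/\sqrt k$, this is $o(\sqrt n)$ in probability by Donsker's theorem.

\step{Step 3: The skew products are Bernoulli.} Fix either fibre. Consider a finite partition $\cQ\otimes\cP$, where $\cQ$ depends only on $\bY_0$ and finitely many levels, and $\cP$ is one of the $\cP_k$. Take $k_0$ above all these levels, and $k_1>k_0$.

For $k_0\leq k\leq k_1$, call a $k$-epoch \textbf{free} if it contains no break of a higher level and lies in no epoch of a level in $(k,k_1]$. Free epochs are pairwise disjoint. Considering the highest level in $[k_0,k_1]$ that has an epoch containing $0$, we see that time $0$ lies in no free epoch with probability at most
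\[\prod_{k=k_0}^{k_1}\Big(1-\frac1k\Big)+\sum_{j>k_0}\frac{4m_{j-1}}{\ell_j}.\]
This is arbitrarily small for suitable $k_0$ and $k_1$.

Put $f:=\sum_{k\leq k_1}f_k$, $\tilde\s:=\s-f\circ S+f$ and $\tilde x:=T^{-f(y)}x$. Then $\tilde x$ has law $\mu$ and is independent of $y$. At a time $t$ in a free $k$-epoch $e$,
\[T^{\s_t}x=T^{J_e+v_t}\tilde x_e,\qquad\tilde x_e:=T^{\tilde\s_{t_e}}\tilde x,\qquad v_t:=\beta_t-\beta_{t'}+\sum_{j<k}f_j\circ S^t,\]
and $|v_t|\leq\ell_k+D_k$.

Condition on $\tilde x$ and on all of $y$ except the variables that determine $J_e$ for the free epochs. This fixes the $\cQ$-name, the points $\tilde x_e$ and the numbers $v_t$, while the $J_e$ remain independent and uniform. Independently for each free epoch, couple $W_k(T^{J_e}\tilde x_e)$ optimally with a fresh word having the $\mu$-law of $W_k$.

Form a new process by keeping the $\cQ$-name, reading the colour at time $t$ from position $v_t$ of the fresh word, and using a fixed colour outside the free epochs. It is a factor of an i.i.d.\ process. It differs from the $(\cQ\otimes\cP)$-process at time $0$ with probability at most the bound above plus $\sum_{k\geq k_0}4^{-k}$. So the latter process is a $\bar d$-limit of Bernoulli processes. Increasing sequences of these partitions generate, and therefore $\bY\ltimes_\s\bX_i$ is Bernoulli.

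Finally, replace $\bY$ by the factor generated by $\s$. This is Bernoulli, and it has finite entropy because $\s$ is integrable and integer-valued. The two new skew products are Bernoulli with that same entropy, so they are isomorphic.
\end{proof}

\section{Further questions and directions}\label{sec:further}

We have not found the exact boundary of Theorem A. By Corollary E, when a fibre has positive entropy the cocycle of Proposition~\ref{prop:donsker} violates every bound $G_n=O(n^{1-\gamma})$. This leaves a gap.

\begin{ques}
Which bounds of the form $G_n=O(n/b_n)$, with $b_n$ growing more slowly than any power, suffice in Theorem D for bounded cocycles?
\end{ques}

Our results only obstruct equivalences, and it is natural to ask for a converse.

\begin{ques}
Among skew products over Gibbs pairs with Bernoulli fibres of finite positive entropy, are the two Kakutani invariants of Theorem B complete?
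\end{ques}

\end{document}
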